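# Almost Coplanar Points and the Motzkin–Schmidt Problem in Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** By the pigeonhole principle, any $n$ points of the unit cube in $\mathbb R^d$ include $d+1$ that lie in a slab of width $O(1/n)$. Motzkin and Schmidt conjectured that in the plane a width of $o(1/n)$ suffices. To our knowledge, the order $1/n$ has not been improved for arbitrary point sets in any dimension $d\ge2$. We prove the analogue of their conjecture in every dimension $d\ge3$, with a polynomial saving: some $d+1$ of the points lie in a slab of width $O(n^{-1-\varepsilon})$, where $\varepsilon=10^{-5}$. The proof combines a separation property of central projections, Roth's orthogonality method, and two counting arguments for nearly parallel segments in space. We derive consequences for grids, for systems of unit vectors and for points on the sphere. The planar conjecture is not settled here.

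## 1 Introduction

A basic question of discrete geometry asks how far a large point set can stay from being degenerate. A *slab* in $\mathbb R^d$ is the closed region between two parallel hyperplanes, and its width is the distance between them. Define

$$
\Phi_d(n)=\sup_{\substack{X\subset[0,1]^d\\ |X|=n}}\ \min\{\operatorname{width}(S):\ S\text{ is a slab},\ |S\cap X|\ge d+1\}. \tag{1.1}
$$

Any $d$ points lie on a hyperplane, so $d+1$ is the first nontrivial number of points. Cutting the cube into parallel slabs gives $\Phi_d(n)\le(d+o(1))/n$. The problem is whether the freedom to rotate the slab improves this order.

For $d=2$ the question was raised by Motzkin in the early 1960s and later, independently, by Schmidt. Their conjecture is that $\Phi_2(n)=o(1/n)$; see Brass, Moser and Pach (2005, §11.2) and Cohen, Pohoata and Zakharov (2023, §7). Beck (1990) proved the corresponding bound for sets with one point in each cell of a square grid. For arbitrary sets, Bhowmick and Gottwald (2026) recently obtained $\Phi_2(n)\le(3/4+o(1))/n$, and they list the conjecture as open. Planar upper bounds pass to higher dimensions by projection (Lemma 2.3), but this has so far given only the order $1/n$.

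An example shows one of the difficulties. Take the grid $m^{-1}\{1,\dots,m\}^3$, with $n=m^3$. Four of its points are either exactly coplanar or span a tetrahedron of volume at least $1/(6n)$. In the second case every slab containing them has width at least a constant times $1/n$. So all the much thinner slabs with four points lie along exceptional planes. An argument that controls only typical planes will miss them.

More is known when width is replaced by area or volume, which is Heilbronn's problem. After work of Schmidt (1972), the first polynomial saving was found by Roth (1972) and improved by Komlós, Pintz and Szemerédi (1981). Cohen, Pohoata and Zakharov (2023) related Roth's argument to the high–low method of Guth, Solomon and Wang (2019), and in 2025 they reached the bound $n^{-7/6+o(1)}$. Zakharov (2024) used projections to obtain bounds for simplices in higher dimensions. These results do not bound (1.1), because a simplex can have small volume on account of short edges without being unusually thin.

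We prove that

$$
\Phi_d(n)\le C_d\,n^{-1-\varepsilon}\qquad\text{for every }d\ge3,\qquad \varepsilon=10^{-5}. \tag{1.2}
$$

The essential case is $d=3$. Given a set with no four almost coplanar points, the argument has three parts.

1. Two parallel segments are coplanar, so the directions spanned by the set repel one another. As a result, central projections of the set are almost as well separated as a planar grid.
2. In each such projection, Roth's method forces about $n$ close pairs to accumulate along roughly $\sqrt n$ exceptional lines.
3. This accumulation is impossible. Pairs that are far apart in space are excluded by a covering argument for a single projection. Pairs that are close in space are excluded by varying the centre of projection.

The first part is in the spirit of Schmidt's (1972) use of regions excluded by pairs of points, and of the pair counting of Demeter and Zhang (2024). The orthogonality estimate in the second part is Roth's, and we prove the version that we need. The main new ingredient is the third part. No outside result is assumed in the proof of (1.2).

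Section 2 introduces repelling configurations and their elementary properties. Section 3 sets up the projections and states the lemmas leading to (1.2), which is Proposition 3.6. Section 4 gives three consequences, and Section 5 describes what remains open. All proofs are in Appendices A–J.

## 2 Repelling Configurations

### 2.1 Background and Preliminaries

We write $a\lesssim b$ or $a=O(b)$ when $|a|\le Cb$ for a constant $C$ depending at most on the dimension. A set is *$\rho$-separated* if distinct points are at distance at least $\rho$. A *pair* is a set of two distinct points, and its *length* is their distance. The *angle* between two pairs is the angle in $[0,\pi/2]$ between the directions they span.

Standard packing bounds are used without comment. For example, a rectangle with sides $a,b\ge\rho$ contains $O(ab/\rho^2)$ points of a $\rho$-separated planar set.

**Definition 2.1.** A finite set $X\subset\mathbb R^d$ with at least $d+1$ points is *$\delta$-repelling* if no $d+1$ of its points lie within distance $\delta$ of a common hyperplane.

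Thus $\Phi_d(n)>2\delta$ exactly when the unit cube contains a $\delta$-repelling set of $n$ points.

### 2.2 Properties

**Lemma 2.1.** *Let $X\subset\mathbb R^d$ be $\delta$-repelling.*

- **A1.** *At most $d(1+s/\delta)$ points of $X$ lie within distance $s$ of any hyperplane.*
- **A2.** *If $d=3$, every pair in $X$ has length greater than $\delta$. Moreover, the angle $\alpha$ between two distinct pairs of length at most $\zeta$ satisfies $\sin\alpha>\delta/\zeta$.*

The separation of directions in A2 has no planar counterpart. It yields the following estimate.

**Lemma 2.2.** *Let $X\subset[-3,3]^3$ be $\delta$-repelling, where $\delta\le1/2$, and let $\rho\ge\delta$. The number of pairs in $X$ whose projections onto the first two coordinates are at distance at most $\rho$ is*

$$
O\big((\rho/\delta)^2\log(1/\delta)\big).
$$

The next lemma reduces (1.2) to dimension three.

**Lemma 2.3.** *If $d\ge3$ and $m=\lfloor(n-1)/d\rfloor\ge d$, then $\Phi_d(n)\le2\Phi_{d-1}(m)$.*

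## 3 Central Projections and Attached Pairs

### 3.1 Projective Charts

Let $U=[0,1]^2\times[2,3]$. For $q\in[0,1]^3$ and $p\in U$, put

$$
T_q(p)=\frac{(p_1-q_1,\ p_2-q_2,\ 1)}{p_3-q_3}\in[-1,1]^2\times[1/3,1].
$$

Let $\pi_q(p)$ denote the first two coordinates of $T_q(p)$. The map $\pi_q$ is central projection from $q$, and the third coordinate of $T_q$ records depth. The inverse map

$$
T_q^{-1}(x,y,z)=q+(x,y,1)/z
$$

is Lipschitz on $[-1,1]^2\times[1/3,1]$ with an absolute constant.

### 3.2 Parameter Calibration

Throughout this section and its proofs, $n$ exceeds a sufficiently large absolute constant. With $\varepsilon=10^{-5}$, set

$$
K=n^{2\varepsilon},\quad \delta=\frac1{Kn},\quad \rho=\frac1{K\sqrt n},\quad
M=K^{36},\quad u=M\rho,\quad w=\frac\delta u=\frac1{M\sqrt n},\quad H=K^{404}. \tag{3.1}
$$

Here $\rho$ is the separation of projected points, $u$ is the length of the projected pairs that we study, and $w$ is the half-width of the strips along which these pairs accumulate. Since

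$$
\sqrt n=K^{25000},
$$

we have $\delta<w<\rho<u<1$, and each of these quantities is smaller than the next by a positive power of $n$.

### 3.3 Theoretical Properties

We consider finite sets $Q$ and $P$ satisfying three conditions.

- **B1.** We have $Q\subset[0,1]^3$ and $P\subset U$, with $|Q|=n$ and $|P|=2n$. The union $P\cup Q$ is $\delta$-repelling, and $P$ is $\rho$-separated.
- **B2.** For each $q\in Q$ there is a set $P_q\subset P$ of $n$ points such that $|\pi_q(p)-\pi_q(p')|\ge\rho$ for distinct $p,p'\in P_q$.
- **B3.** For each $q\in Q$, the set $T_q(P_q)$ is $2\delta$-repelling in $\mathbb R^3$, and the set $\pi_q(P_q)$ is $2\delta$-repelling in $\mathbb R^2$.

**Lemma 3.1.** *If $N$ is sufficiently large and $\Phi_3(N)>2N^{-1-\varepsilon}$, then there are sets satisfying B1–B3 with $n=\lfloor N/(\log N)^2\rfloor$.*

We will show that B1–B3 are incompatible.

**Definition 3.1.** Fix $q\in Q$. A pair $\{p,p'\}\subset P_q$ is *attached* to a line $\ell\subset\mathbb R^2$ if

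1. $|\pi_q(p)-\pi_q(p')|\le u$;
2. both projected points are within distance $w$ of $\ell$;
3. their signed distances from $\ell$ differ by at most $\delta$.

An attached pair is *long* if the third coordinates of $T_q(p)$ and $T_q(p')$ differ by more than $H\rho$. Otherwise it is *short*.

The first step uses only the planar set $\pi_q(P_q)$.

**Lemma 3.2.** *Assume B1–B3. For every $q\in Q$ there is a family $\mathcal L_q$ of at most $K^{90}\sqrt n$ lines such that at least $n$ distinct pairs in $P_q$ are attached to members of $\mathcal L_q$.*

To study the pairs attached to one line $\ell$, apply a rigid motion to the first two coordinates so that $\ell$ becomes $y=0$. Order the two points of each attached pair arbitrarily. In these *adapted coordinates*, write the image under $T_q$ of the $i$th pair as

$$
(x_i,y_i,z_i),\qquad (x_i+a_i,\ y_i+b_i,\ z_i+h_i).
$$

By B2 and Definition 3.1,

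$$
|y_i|\le w,\qquad |b_i|\le\delta,\qquad \rho/2\le|a_i|\le u. \tag{3.2}
$$

**Lemma 3.3.** *Assume B1–B3. Two distinct pairs attached to the same line are disjoint. If they are indexed by $1$ and $2$, and $\Delta x=x_2-x_1$, $\Delta y=y_2-y_1$, $\Delta z=z_2-z_1$, then*

$$
\delta\,|\Delta x|\le u\,|\Delta y|, \tag{3.3}
$$

$$
\delta\,|h_1\Delta x-a_1\Delta z|\le|\Delta y|\,|h_1a_2-a_1h_2|. \tag{3.4}
$$

Inequality (3.3) is planar, whereas (3.4) expresses that the two pairs are not almost coplanar in space. For long pairs, (3.4) confines the positions $x_i$ to a set of small total length.

**Lemma 3.4.** *Assume B1–B3. For every $q\in Q$ and every line $\ell$, the number of long pairs attached to $\ell$ is $O(K^{-91}\sqrt n\log n)$.*

For short pairs we use all centres of projection together.

**Lemma 3.5.** *Assume B1–B3, and for each $q\in Q$ let $\mathcal L_q$ be any family of at most $K^{90}\sqrt n$ lines. Then for some $q\in Q$, fewer than $n/2$ short pairs in $P_q$ are attached to members of $\mathcal L_q$.*

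These lemmas give the main result.

**Proposition 3.6.** *Let $\varepsilon=10^{-5}$. For every $d\ge3$ there is a constant $C_d$ such that any $n\ge d+1$ points of $[0,1]^d$ include $d+1$ points in a slab of width at most $C_dn^{-1-\varepsilon}$.*

## 4 Illustrations

Proposition 3.6 applies directly in three related settings.

**Proposition 4.1.** *Let $\varepsilon=10^{-5}$.*

1. *For $d\ge3$ and $L\ge1$, a subset of $[0,L]^d$ with at most $d$ points in every slab of width one has $O(L^{1/(1+\varepsilon)})$ points.*
2. *For $n\ge m\ge4$, any $n$ unit vectors in $\mathbb R^m$ include $m$ that form a matrix with least singular value $O(n^{-1-\varepsilon})$.*
3. *Any $n\ge4$ points of the unit sphere in $\mathbb R^3$ include four in a spherical zone of area $O(n^{-1-\varepsilon})$, where a zone is the intersection of the sphere with a slab.*

The first statement separates approximate from exact general position. For a prime $L$, the $L$ grid points obtained by reducing $(t,t^2,\dots,t^d)$ modulo $L$ have at most $d$ points on each hyperplane, by the Vandermonde determinant. Once hyperplanes are thickened to unit width, the largest possible number of points drops by a power of $L$.

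## 5 Discussion and Future Work

The pigeonhole bound for (1.1) is therefore off by a power of $n$ in every dimension $d\ge3$. The exponents in (3.1) were chosen to keep the estimates simple and have not been optimized. The modular moment curve gives $\Phi_d(n)\gtrsim n^{-d}$ (see Barequet 2001), so the true order is still far from determined.

Our argument does not prove the planar conjecture. Both the separation in Lemma 2.2 and inequality (3.4) depend on the fact that two lines in space are usually skew. Nor does the argument place $d+2$ points in a slab of width $o(1/n)$. Whether slabs of width $1/n$ must contain arbitrarily many points is a higher-dimensional form of the occupancy question studied by Demeter and Zhang (2024), and we leave it open.

## Appendix A. Proof of Lemma 2.1

A slab of width $2s$ is covered by at most $1+s/\delta$ slabs of width $2\delta$, each containing at most $d$ points. This proves A1.

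Let $d=3$. No three points of $X$ are within $\delta$ of a line, since a plane containing that line and any fourth point would violate Definition 2.1. In particular, no two points are within $\delta$ of each other.

Suppose that two distinct pairs $\{p,p'\}$ and $\{r,r'\}$ of length at most $\zeta$ make an angle with $\sin\alpha\le\delta/\zeta$. Then $r'$ is within $\delta$ of the line through $r$ parallel to $p'-p$. If the pairs share a point, label them so that $r=p$. We then have three points within $\delta$ of a line. If the pairs are disjoint, a plane containing this line and the line $pp'$ is within $\delta$ of all four points. Both cases are impossible. ∎

## Appendix B. Proof of Lemma 2.2

By A2, the lengths of pairs fall into $O(\log(1/\delta))$ dyadic ranges $(\zeta/2,\zeta]$. Consider the pairs in one range whose projections are at distance at most $\rho$. Represent each direction by a unit vector with nonnegative third coordinate.

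These vectors lie in a spherical cap of radius $O(\rho/\zeta)$ about $(0,0,1)$. By A2, their mutual angles exceed $\delta/\zeta$. Their number is therefore $O((1+\rho/\delta)^2)=O((\rho/\delta)^2)$. Summing over the ranges proves the lemma. ∎

## Appendix C. Proof of Lemma 2.3

Let $X\subset[0,1]^d$ have $n$ points, and fix $q\in X$. For at least $m$ of the other points $p$, the same coordinate of $p-q$ has the largest absolute value. We may assume it is the last. Map $m$ such points to

$$
\bar p=\frac{(p_1-q_1,\dots,p_{d-1}-q_{d-1})}{p_d-q_d}\in[-1,1]^{d-1}.
$$

If two images coincide, then three points of $X$ are collinear, and so $d+1$ points lie on a hyperplane.

Otherwise, by rescaling (1.1), there are a unit vector $\nu\in\mathbb R^{d-1}$ and a real number $t$ such that $d$ of the images satisfy $|\nu\cdot\bar p-t|\le\Phi_{d-1}(m)$. Multiplying by $|p_d-q_d|\le1$ gives

$$
|(\nu,-t)\cdot(p-q)|\le\Phi_{d-1}(m).
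$$

Since $|(\nu,-t)|\ge1$, these $d$ points and $q$ lie in a slab of width $2\Phi_{d-1}(m)$. ∎

## Appendix D. Proof of Lemma 3.1

Let $X\subset[0,1]^3$ be a $\delta_0$-repelling set of $N$ points, where $\delta_0=N^{-1-\varepsilon}$.

*Two layers.* Put $J=\lceil\log_{3/2}(N^2)\rceil$ and start with the interval $I=[0,1]$. If each closed outer third of $I$ contains the third coordinates of at least $N/(2J)$ points, stop. Otherwise remove an outer third that contains fewer, and repeat with the closure of what remains.

After $J$ removals, at least $N/2$ points would lie in a slab of width $N^{-2}\le\delta_0$. This is impossible, so the process stops. Stretch the third coordinate affinely so that the final interval becomes $[0,3]$. The inverse map is $1$-Lipschitz and takes planes to planes, so the image of $X$ is still $\delta_0$-repelling. For large $N$ it has at least $N/(2J)\ge3n$ points in each of $[0,1]^3$ and $U$.

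*Condition B1.* Set $\eta=K^{1/4}\delta$. Since

$$
\frac{\delta_0}{\delta}=\frac{n^{1+2\varepsilon}}{N^{1+\varepsilon}}\gtrsim\frac{K^{1/2}}{(\log N)^3},
$$

we have $\delta_0\ge30\eta$. Also $2\delta\le\eta\le\rho$. By Lemma 2.2, an $\eta$-repelling subset of $[-3,3]^3$ has only

$$
O\big((\rho/\eta)^2\log n\big)=O(K^{-1/2}n\log n)=o(n) \tag{D.1}
$$

pairs whose projections onto the first two coordinates are within $\rho$. Delete one point from each such pair in $U$, and choose $2n$ of the remaining points to form $P$. Choose any $n$ of the points in $[0,1]^3$ to form $Q$. Then B1 holds, and $P\cup Q$ is in fact $30\eta$-repelling.

*Conditions B2 and B3.* Fix $q\in Q$. Let $g(x,y,z)=\alpha x+\beta y+\gamma z+t$ with $\alpha^2+\beta^2+\gamma^2=1$. Then

$$
\Lambda(p):=(p_3-q_3)\,g(T_q(p))=v\cdot(p-q)+\gamma,\qquad v=(\alpha,\beta,t).
$$

Suppose that $p\in P$ satisfies $|g(T_q(p))|\le\eta$. Then $|\Lambda(p)|\le3\eta$. Since $|p-q|\le4$,

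$$
1\le|v|+|\gamma|\le5|v|+3\eta,
$$

so $|v|\ge1/10$. Hence $p$ is within $30\eta$ of the plane $\Lambda=0$.

It follows that at most three points of $P$ satisfy $|g(T_q(p))|\le\eta$. If $\gamma=0$, the plane $\Lambda=0$ contains $q$, so at most two do. Thus $T_q(P)$ is $\eta$-repelling, and no three points of $P$ have their images under $\pi_q$ within $\eta$ of a line.

Apply (D.1) to $T_q(P)$, delete one point from each close pair, and keep $n$ of the remaining points. Their preimages form a set $P_q$ satisfying B2 and B3. ∎

## Appendix E. Proof of Lemma 3.2

Let $S=\pi_q(P_q)\subset[-1,1]^2$. This set has $n$ points, is $\rho$-separated and is $2\delta$-repelling. Put

$$
W=1/M,\qquad \phi=K^{-6},\qquad w_0=\phi w=K^{-42}n^{-1/2},
$$

so that $\delta<w_0<\rho<u<W<\phi$.

Identify an oriented line $\ell$ with its parameters $(\theta,t)\in(\mathbb R/2\pi\mathbb Z)\times\mathbb R$, and write

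$$
\ell(x)=x\cdot(\cos\theta,\sin\theta)-t
$$

for the signed distance. On the parameter space we use the maximum metric and the measure $d\theta\,dt$. For $x\in S$, the function $\ell\mapsto\ell(x)$ is $3$-Lipschitz.

*Step 1: close pairs.* Let $E$ be the set of pairs in $S$ of length at most $u$. Partition $[-1,1]^2$ into $O(u^{-2})$ squares of diameter at most $u$. Since $nu^2=K^{70}$ is large, the Cauchy–Schwarz inequality gives

$$
|E|\gtrsim n^2u^2=K^{70}n. \tag{E.1}
$$

For each $e\in E$, choose a base point $p_e\in e$ and an oriented line $\ell_e$ containing $e$. We shall use the following observation twice.

> (∗) A given point is the base point of $O(M)$ pairs $e$ with $\ell_e$ in a given parameter ball of radius at most $W$.

Indeed, the other endpoints lie in a rectangle with sides $2u$ and $2uW=2\rho$.

*Step 2: most pairs lie in well-populated strips.* Call $e$ *poor* if fewer than $K^{-3}nW$ points of $S$ are within $W/2$ of $\ell_e$. Cover the parameter region $|t|\le2$ by $O(M^2)$ balls of radius $W/12$.

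Suppose one of these balls contains $\ell_e$ for a poor pair $e$. Every pair whose line lies in that ball has its base point within $W/2$ of $\ell_e$. By (∗), there are $O(K^{-3}nWM)$ such pairs. The total number of poor pairs is therefore

$$
O(M^2K^{-3}n)=O(K^{69}n). \tag{E.2}
$$

*Step 3: every other pair produces a fluctuation.* Cover $[-1,1]^2$ by $O(K^{12})$ squares $G$ of side $\phi$. Let $S_G$ be the set of points of $S$ at distance at least $\phi$ from $G$. Define

$$
\psi_s(v)=\frac1s\Big(1-\frac{|v|}s\Big)_+,\qquad F_{G,s}(\ell)=\sum_{x\in S_G}\psi_s(\ell(x)).
$$

Let $e$ be a pair that is not poor, and let $G$ contain $p_e$. The points of $S\setminus S_G$ within $W/2$ of $\ell_e$ lie in a rectangle with sides $6\phi$ and $W$. Their number is $O(\phi W/\rho^2)=O(K^{-4}nW)$. Hence at least $\frac12K^{-3}nW$ points of $S_G$ are within $W/2$ of $\ell_e$, and

$$
F_{G,W}(\ell_e)\ge\tfrac14K^{-3}n.
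$$

On the other hand, no $x\in S_G$ is within $w_0$ of $\ell_e$. Such a point would be at distance at least $\phi>u$ from $p_e$. The line through $p_e$ and $x$ would then pass within $uw_0/\phi=\delta$ of the other endpoint of $e$, contrary to B3. Thus $F_{G,s}(\ell_e)=0$ for $s\le w_0$.

There are $O(\log n)$ scales $s=2^{-j}W$ with $j\ge0$ and $s>w_0$. By telescoping, $\ell=\ell_e$ satisfies

$$
|F_{G,s}(\ell)-F_{G,s/2}(\ell)|\ge K^{-4}n \tag{E.3}
$$

at one of these scales. Call a line *$s$-exceptional* if it satisfies (E.3) for some $G$.

*Step 4: Roth's orthogonality estimate.* Fix $G$ and $s$. Put $D=F_{G,s}-F_{G,s/2}$, $\chi=\psi_s-\psi_{s/2}$ and $\Psi=\chi*\chi$. The function $\Psi$ is supported in $[-2s,2s]$, has integral zero and is $O(1/s)$. Since $\chi$ is even,

$$
\iint D^2\,dt\,d\theta=\sum_{x,x'\in S_G}\int_0^{2\pi}\Psi(|x-x'|\cos\theta)\,d\theta .
$$

Each integral on the right is $O(1/s)$. If $\lambda=|x-x'|\ge4s$, it equals

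$$
2\int\Psi(v)\Big(\frac1{\sqrt{\lambda^2-v^2}}-\frac1\lambda\Big)dv=O(s^2/\lambda^3).
$$

A disc of radius $2^is$ contains $O(1+4^is^2/\rho^2)$ points of $S$. Summing over dyadic distances gives

$$
\iint D^2\,dt\,d\theta\lesssim n\sum_{i\ge0}\frac{1+4^is^2/\rho^2}{8^is}\lesssim ns\Big(\frac1{s^2}+\frac1{\rho^2}\Big). \tag{E.4}
$$

By A1, only $O(s/\delta)$ terms of $D$ are nonzero at any line. Each term is $O(s^{-2})$-Lipschitz, so $D$ is $O(Kn/s)$-Lipschitz. Around a line satisfying (E.3), we therefore have $|D|\ge\frac12K^{-4}n$ on a ball of radius $cK^{-5}s$, where $c>0$ is absolute. This ball contributes $\gtrsim K^{-18}n^2s^2$ to (E.4).

For an $s$-separated family of such lines, these balls are disjoint. Take a maximal family for each of the $O(K^{12})$ squares $G$. We conclude that the $s$-exceptional lines are covered by

$$
O\!\left(\frac{K^{30}}{ns}\Big(\frac1{s^2}+\frac1{\rho^2}\Big)\right) \tag{E.5}
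$$

parameter balls of radius $s$.

*Step 5: conclusion.* For $\rho\le s\le W$, the quantity (E.5) is $O(K^{32}/s)$. The pairs whose lines lie in one ball have their base points within $3s$ of a fixed line. By A1 and (∗), there are $O(Ms/\delta)=O(K^{37}ns)$ of them. All these scales together account for $O(K^{69}n\log n)$ pairs.

Comparing with (E.1) and (E.2), we find $\gtrsim K^{70}n$ pairs whose lines are $s$-exceptional for some $w_0<s<\rho$. By (E.5), these lines are covered by

$$
\lesssim\sum_{w_0<s<\rho}\frac{K^{30}}{ns^3}\Big(\frac s{w_0}\Big)^2\lesssim\frac{K^{30}}{nw_0^3}=K^{156}\sqrt n
$$

balls of radius $w_0$. Assign each of these pairs to one ball containing its line. Keep the $\lfloor K^{90}\sqrt n\rfloor$ balls with the most pairs, or all the balls if there are fewer. They carry $\gtrsim K^{70+90-156}n=K^4n$ pairs, which is at least $n$.

Let $\mathcal L_q$ consist of the centres of the retained balls. If $e=\{x,x'\}$ and $\ell_e$ is within $w_0$ of a centre $\ell$, then

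$$
|\ell(x)|,\ |\ell(x')|\le3w_0\le w,\qquad |\ell(x)-\ell(x')|\le uw_0\le\delta.
$$

The corresponding pair in $P_q$ is therefore attached to $\ell$. ∎

## Appendix F. Proof of Lemma 3.3

If the two pairs shared a point, all three projected points would be within $\delta$ of the line through the shared point parallel to $\ell$. This contradicts B3, so the pairs are disjoint.

Suppose (3.3) fails. Then $\Delta x\ne0$, and the line through $(x_1,y_1)$ and $(x_2,y_2)$ has slope of absolute value less than $\delta/u$. By (3.2), it passes within $2\delta$ of $(x_1+a_1,y_1+b_1)$. This contradicts B3.

Suppose (3.4) fails. Then $\Gamma=h_1\Delta x-a_1\Delta z\ne0$. The plane

$$
y=y_1+\frac{\Delta y}{\Gamma}\big(h_1(x-x_1)-a_1(z-z_1)\big)
$$

contains $(x_1,y_1,z_1)$ and $(x_2,y_2,z_2)$. The other two endpoints differ from it in the $y$-coordinate by

$$
b_1\qquad\text{and}\qquad b_2-\frac{\Delta y}{\Gamma}(h_1a_2-a_1h_2).
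$$

Both have absolute value at most $2\delta$. Thus four distinct points of $T_q(P_q)$ are within $2\delta$ of a plane, again contradicting B3. ∎

## Appendix G. Proof of Lemma 3.4

Divide the long pairs attached to $\ell$ into $O(\log n)$ classes of the form $\zeta\le|h_i|<2\zeta$, where $\zeta\ge H\rho=K^{368}u$. Fix a class and put

$$
k=\lfloor K^{92}\rfloor,\qquad Y_i=\frac{y_i}w\in[-1,1],\qquad \sigma_i=\frac{\zeta a_i}{uh_i}\in[-1,1].
$$

Apply (3.4) to pairs $i$ and $j$, and divide by $\delta|h_i|$. Using $|z_i-z_j|\le1$ and $uw=\delta$, we get

$$
|x_i-x_j|\le\Big|\frac{a_i}{h_i}\Big|+\frac{|y_i-y_j|\,|h_j|}{\delta}\Big|\frac{a_i}{h_i}-\frac{a_j}{h_j}\Big|
\le k^{-4}+2\,|Y_i-Y_j|\,|\sigma_i-\sigma_j|. \tag{G.1}
$$

Partition $[-1,1]^2$ into a grid of equal cells with $k^2$ rows and $k^2$ columns. Place pair $i$ in the cell containing $(Y_i,\sigma_i)$. By (G.1), two pairs in the same cell have $|x_i-x_j|\le9k^{-4}$. Two pairs in the same row, or in the same column, have $|x_i-x_j|\le9k^{-2}$.

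Call a row *light* if it has at most $k$ occupied cells, and *heavy* otherwise. The light rows contain at most $k^3$ occupied cells. Their values $x_i$ are covered by at most $k^3$ intervals of length $9k^{-4}$.

Choose a maximal family of heavy rows whose sets of occupied columns are pairwise disjoint. It has at most $k$ members. Fix one representative pair in each chosen row. By maximality, every heavy row shares an occupied column with a chosen row. Hence any pair in a heavy row is joined to a representative by three moves: one within its row, one within a column, and one within the chosen row. The values $x_i$ from heavy rows are therefore covered by at most $k$ intervals of length $54k^{-2}$.

Altogether the $x_i$ are covered by intervals of total length $O(1/k)$, each of length at least $k^{-4}\ge\rho$. The points $(x_i,y_i)$ are distinct by Lemma 3.3, and so are $\rho$-separated. Since $|y_i|\le w=K^{-35}\rho$, the numbers $x_i$ are $\rho/2$-separated. The class thus contains

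$$
O\Big(\frac1{k\rho}\Big)=O(K^{-91}\sqrt n)
$$

pairs. Summing over the classes completes the proof. ∎

## Appendix H. Proof of Lemma 3.5

Suppose that for every $q\in Q$ we can select $\lceil n/2\rceil$ short pairs attached to members of $\mathcal L_q$. Put

$$
R=H^{14}=K^{5656}.
$$

The image of a short pair under $T_q$ has length at most $u+H\rho\le2H\rho$. Since $T_q^{-1}$ is Lipschitz, the pair itself has length $O(H\rho)$. By B1 its length is at least $\rho$. We will count a family of quintuples in two ways.

*Lower bound.* Fix $q$. Order each selected pair and assign it to one line of $\mathcal L_q$ to which it is attached. For each line, divide the range $[-w,w]$ of the adapted coordinate $y$ into intervals of length at most $R\delta$. This takes at most $2/(Ru)+1\lesssim\sqrt n/R$ intervals.

A *bin* consists of a line together with one of its intervals, so there are $O(K^{90}n/R)$ bins. Place each selected pair in the bin given by its line and its value $y_i$. By the Cauchy–Schwarz inequality, and because $R/K^{90}$ is large, there are $\gtrsim K^{-90}Rn$ ordered choices of two distinct pairs $(p,p')$ and $(r,r')$ in a common bin.

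Let $\mathcal T$ be the set of all resulting quintuples $(q,p,p',r,r')$. Summing over $q$ gives

$$
|\mathcal T|\gtrsim K^{-90}Rn^2. \tag{H.1}
$$

*Geometry of a quintuple.* Index $(p,p')$ by $1$ and $(r,r')$ by $2$. We have $|\Delta y|\le R\delta$, so (3.3) gives $|\Delta x|\le Ru$. By (3.4),

$$
|a_1\Delta z|\le|h_1\Delta x|+R\,|h_1a_2-a_1h_2|\le3RH\rho u.
$$

Since $|a_1|\ge\rho/2$, it follows that $|\Delta z|\le6RHu\le RH^2\rho$. Applying $T_q^{-1}$, we obtain

$$
|r-p|\lesssim RH^2\rho. \tag{H.2}
$$

For $v\in U$, let $y(v)$ be the signed distance of $\pi_q(v)$ from the line of the bin. The function

$$
\Lambda(v)=(v_3-q_3)\,(y(v)-y_1)
$$

extends to an affine function on $\mathbb R^3$. It vanishes at $q$ and $p$. The first two components of its gradient form a unit vector, so the gradient has length at least one. Moreover, $|\Lambda(p')|\le3\delta$, $|\Lambda(r)|\le3R\delta$, and

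$$
|\Lambda(r')-\Lambda(r)|=|(r'_3-q_3)b_2+(r'_3-r_3)\Delta y|\le3\delta+O(RH\rho\,\delta)\le4\delta .
$$

The unit vector $\nu$ in the direction of the gradient therefore satisfies

$$
\nu\cdot(q-p)=0,\quad |\nu\cdot(p'-p)|\le3\delta,\quad |\nu\cdot(r-p)|\le3R\delta,\quad |\nu\cdot(r'-r)|\le4\delta. \tag{H.3}
$$

*Counting centres.* Fix $p,p'$ and write $e=p'-p$. Also fix a vector $v$ not parallel to $e$ and a number $\beta>0$. Suppose that $q\in Q$ admits a unit vector $\nu$ with $\nu\cdot(q-p)=0$, $|\nu\cdot e|\le3\delta$ and $|\nu\cdot v|\le\beta\delta$. Apply the identity

$$
\det(e,v,x)\,\nu=(\nu\cdot e)\,v\times x+(\nu\cdot v)\,x\times e+(\nu\cdot x)\,e\times v
$$

with $x=q-p$. It gives

$$
|(e\times v)\cdot(q-p)|\lesssim\delta\,(|v|+\beta|e|).
$$

This confines $q$ to a slab that does not depend on $\nu$. By A1, the number of such $q$ is

$$
O\!\left(1+\frac{|v|+\beta|e|}{|e\times v|}\right). \tag{H.4}
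$$

*Upper bound.* Because $P$ is $\rho$-separated, there are $O(H^3n)$ possibilities for $(p,p')$. Fix one, and distinguish two cases.

First suppose that $r$ is at distance at least $\rho$ from the line $pp'$. By (H.2), there are $O((RH^2)^3)$ choices of $r$, and then $O(H^3)$ choices of $r'$. Use (H.3) and (H.4) with $v=r-p$ and $\beta=3R$. Since $|e\times v|\ge\rho|e|\ge\rho^2$, there are $O(RH^2/\rho)$ choices of $q$. This case contributes

$$
O(R^4H^{11}/\rho). \tag{H.5}
$$

Now suppose that $r$ is within $\rho$ of the line $pp'$. By (H.2), it lies in a cylinder of radius $\rho$ and length $O(RH^2\rho)$. There are $O(RH^2)$ choices of $r$, and hence $J=O(RH^5)$ choices of $(r,r')$. List the angles they make with $\{p,p'\}$ as $\alpha_1\le\dots\le\alpha_J$.

Each unordered pair occurs at most twice in this list, and none equals $\{p,p'\}$. By A2, the distinct pairs in the list, together with $\{p,p'\}$, have mutual angles $\gtrsim\delta/(H\rho)$. Packing their directions on the sphere gives

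$$
\alpha_j\gtrsim\frac{\sqrt j\,\delta}{H\rho}\qquad(1\le j\le J).
$$

Use (H.3) and (H.4) with $v=r'-r$ and $\beta=4$. Both $e$ and $v$ have length at least $\rho$, so the $j$th choice admits

$$
O\Big(\frac1{\rho\,\alpha_j}\Big)=O\Big(\frac H{\delta\sqrt j}\Big)
$$

centres $q$. Summing over $j$, this case contributes

$$
O(H\sqrt J/\delta)=O(R^{1/2}H^{7/2}/\delta). \tag{H.6}
$$

Combine (H.5) and (H.6), using $1/\rho=K\sqrt n$ and $1/\delta=Kn$:

$$
|\mathcal T|\lesssim KR^4H^{14}n^{3/2}+KR^{1/2}H^{13/2}n^2 .
$$

Comparing with (H.1) and substituting $R=H^{14}$, $H=K^{404}$ and $\sqrt n=K^{25000}$, we obtain

$$
1\lesssim K^{91}\big(H^{56}n^{-1/2}+H^{-1/2}\big)=K^{-2285}+K^{-111}.
$$

This is false for large $n$. ∎

## Appendix I. Proof of Proposition 3.6

Suppose that $\Phi_3(N)>2N^{-1-\varepsilon}$ for a sufficiently large $N$. Lemma 3.1 provides sets satisfying B1–B3. For each $q\in Q$, take the family $\mathcal L_q$ from Lemma 3.2, to whose members at least $n$ pairs are attached.

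By Lemma 3.4, the number of these pairs that are long is

$$
O\big(K^{90}\sqrt n\cdot K^{-91}\sqrt n\log n\big)=o(n).
$$

So for every $q\in Q$ at least $n/2$ of them are short, which contradicts Lemma 3.5. Hence $\Phi_3(N)\le2N^{-1-\varepsilon}$ for all large $N$.

Induction on $d$ using Lemma 2.3 gives $\Phi_d(n)\le C_dn^{-1-\varepsilon}$ for every $d\ge3$ and all large $n$. Enlarging $C_d$ covers the remaining values of $n$. ∎

## Appendix J. Proof of Proposition 4.1

For the first statement, suppose the set has $n\ge d+1$ points and rescale it by $1/L$. Then $1/L\le\Phi_d(n)\le C_dn^{-1-\varepsilon}$, which gives the bound on $n$.

For the second statement we may assume that $k=\lceil n/m\rceil\ge m$. At least $k$ of the vectors have their largest absolute coordinate in the same position, say the last. Map $k$ such vectors $v$ to $(v_1,\dots,v_{m-1})/v_m\in[-1,1]^{m-1}$. If two images coincide, two vectors are parallel and there is a singular choice of $m$ vectors.

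Otherwise, as in Appendix C, there is a vector $\xi$ with $|\xi|\ge1$ such that $|\xi\cdot v|\le\Phi_{m-1}(k)$ for $m$ of the vectors. The matrix with these rows has least singular value at most $\sqrt m\,\Phi_{m-1}(k)$. Since $m-1\ge3$, Proposition 3.6 applies.

For the third statement, apply Proposition 3.6 to the cube $[-1,1]^3$ after rescaling. By Archimedes' formula, a slab of width $\omega$ meets the unit sphere in a set of area at most $2\pi\omega$. ∎
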